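\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title{On hyponormal elements of finite $AW^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $A$ be a unital $C^*$-algebra. An element $x\in A$ is called
hyponormal if its self-commutator $[x^*,x]=x^*x-xx^*$ is positive.
If $A$ has a faithful trace, then every hyponormal element is normal.
By the theorems of Blackadar and Handelman \cite{BH} and Haagerup
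\cite{Ha}, this applies whenever $A$ is simple, stably finite and exact.
Without exactness one has only a quasitrace, and in 2026 OpenAI settled
Kaplansky's problem by showing that quasitraces need not be additive.
The paper \cite{Q} studies the consequences of this result, among them
stably finite $C^*$-algebras and ${\rm II}_1$ $AW^*$-factors with no
trace. In such an algebra some finite sum of self-commutators is
positive and invertible, but this does not decide whether a single
self-commutator can be positive and nonzero. Section 6 of \cite{Q} notes
that this happens in the unital cone over $\mathcal O_2$, which is
stably finite but not simple. It records as open the question whether
a simple stably finite $C^*$-algebra can contain a non-normal hyponormal
element.

In this paper we show that it can, and that the same holds for a
${\rm II}_1$ $AW^*$-factor. In fact, we determine all possible
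distributions of the self-commutator. A probability measure $\mu$ on
$[0,1]$ is the distribution of $[x^*,x]$ for a hyponormal contraction
$x$ in some ${\rm II}_1$ $AW^*$-factor if and only if
$\mu((t,1])\le 1-t$ for all $t$. For example, $[x^*,x]$ can be uniformly
distributed on $[0,1]$, and after rescaling $x$ it can be a projection
of any dimension less than $1$.

We also prove that the answer changes if hyponormality is replaced by
subnormality. Every subnormal element of a finite $AW^*$-algebra, or of
a simple unital stably finite $C^*$-algebra, is normal.

The construction combines three known ideas. The first is that general
configurations of subspaces are expanding, as in the work of Schofield
\cite{Sc} and Reineke \cite{Re}. The second is the Kempf--Ness
construction of a metric from a stability condition \cite{KN}, which was
applied to configurations of subspaces in \cite{Kl,BCCT}. The third is
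the use of Chern classes to obstruct comparison of projections, due to
Villadsen \cite{Vi} and developed by R\o rdam \cite{Ro}. We do not use
OpenAI's theorem. Our result implies the existence of non-additive
quasitraces, for which we claim no priority. We have not compared the
two constructions, and their methods may overlap.

\section{Preliminaries and first results}

\subsection{Preliminaries}

By a quasitrace on a unital $C^*$-algebra $A$ we mean a normalized
$2$-quasitrace in the sense of \cite{BH,Ha}. In particular, a quasitrace
is linear on commutative $C^*$-subalgebras, and it defines a state on
$K_0(A)$. Here $K_0(A)$ is preordered by the classes of projections in
matrix algebras over $A$, and a state is a positive homomorphism
$K_0(A)\to\mathbb R$ sending $[1]$ to $1$.

Throughout, the word \emph{factor} means a finite $AW^*$-factor. A factor
is either a matrix algebra or of type ${\rm II}_1$. We use the following
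standard facts.

(F1) (\cite{Be}) A factor $M$ is a simple, stably finite $C^*$-algebra,
and $\Mat_w(M)$ is again a factor. The projections of $M$ form a complete
lattice. For $y\in M$, the elements $y^*y$ and $yy^*$ are conjugate by
a unitary of $M$.

(F2) (\cite{Be,BH}) A factor has a unique quasitrace $\tau$, which is
faithful. On projections it is the dimension function, so
$$
\tau(e\vee f)+\tau(e\wedge f)=\tau(e)+\tau(f).
$$
The \emph{distribution} of a selfadjoint element $a$ is the probability
measure $\mu_a$ such that $\tau(g(a))=\int g\,d\mu_a$ for continuous $g$.
Its support is the spectrum of $a$. The distribution of a diagonal matrix
is the average of the distributions of its entries. The support projection
$e=e_t(a)$ of $(a-t)_+$ commutes with $a$, and
$$
ae\ge te,\qquad a(1-e)\le t(1-e),\qquad \tau(e)=\mu_a((t,\infty)).
$$

(F3) (\cite{Wr}; \cite{Ha}, Section 4) Let $M_k$, $k\ge1$, be factors and
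$\omega$ a free ultrafilter. The algebra of bounded sequences $(a_k)$,
$a_k\in M_k$, modulo those with $\lim_\omega\tau(a_k^*a_k)=0$, is a
factor with quasitrace $\lim_\omega\tau(a_k)$. We call it the ultraproduct.

(F4) (\cite{BR}) For a unital $C^*$-algebra $A$, every state on $K_0(A)$
comes from a quasitrace.

(F5) (\cite{BH}; \cite{Ha}, Section 4) The quasitraces on $A$ form a
compact convex set under pointwise convergence, which is nonempty if $A$
is stably finite. Each extreme point has the form $\tau\circ\pi$, where
$\pi$ is a unital $*$-homomorphism from $A$ to a factor.

We will apply (F4) and (F5) through the following lemma. Its first step
is the argument of Goodearl and Handelman \cite{GH}.

\begin{lemma}\label{state}
Let $A$ be a unital $C^*$-algebra which has a character, let
$p_1,\dots,p_r\in A$ be projections, and put $\xi=\sum_j[p_j]\in K_0(A)$.
Let $\gamma\in\mathbb R$. Suppose that $m\ge\gamma k$ for all integers
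$k\ge1$ and $m$ such that $k\xi\le m[1]$. Then there is a unital
$*$-homomorphism $\pi$ from $A$ to a factor with
$\sum_j\tau(\pi(p_j))\ge\gamma$.
\end{lemma}

\begin{proof}
For $\eta\in K_0(A)$ put
$$
\rho(\eta)=\inf\{m/k:\ k\ge1,\ m\in\mathbb Z,\ k\eta\le m[1]\}.
$$
This number is finite, since $[1]$ is an order unit and the character
gives a lower bound. The function $\rho$ is subadditive and positively
homogeneous, so it defines a sublinear function on
$K_0(A)\otimes\mathbb Q$. By the Hahn--Banach theorem there is a
homomorphism $f:K_0(A)\to\mathbb R$ with $f\le\rho$ and
$f(\xi)=\rho(\xi)\ge\gamma$. We have $\rho(\pm[1])\le\pm1$, and
$\rho(-\eta)\le0$ for $\eta\ge0$. Hence $f$ is a state.

By (F4), the continuous affine function $\sigma\mapsto\sum_j\sigma(p_j)$
on the set of quasitraces takes a value $\ge\gamma$. It attains its
maximum at an extreme point, and (F5) gives $\pi$.
\end{proof}

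\subsection{Self-commutators and bounded sums}

Call a probability measure $\mu$ on $[0,1]$ \emph{admissible} if
$\mu=\mu_{[x^*,x]}$ for a hyponormal contraction $x$ in some factor.
The next proposition relates admissibility to long sums of positive
elements which stay bounded.

\begin{proposition}\label{sums}
(i) If $\mu$ is admissible, then some factor contains positive elements
$c_1,c_2,\dots$, each with distribution $\mu$, such that
$c_1+\dots+c_N\le1$ for all $N$.

(ii) For each $k\ge1$, let $c_{k,1},\dots,c_{k,N_k}$ be positive elements
of a factor $M_k$ with sum $\le1$. Suppose that $N_k\to\infty$ and that
the measures $N_k^{-1}\sum_i\mu_{c_{k,i}}$ converge weakly to $\mu$. Then
$\mu$ is admissible.
\end{proposition}

\begin{proof}
(i) Put $b=xx^*$, and choose a unitary $u$ with $x^*x=ubu^*$. Let
$c_i=u^{i-1}[x^*,x]u^{1-i}$. Then $c_1+\dots+c_N=u^Nbu^{-N}-b\le1$.

(ii) Fix $k$, and write $N=N_k$, $c_i=c_{k,i}$, $s_i=c_1+\dots+c_i$.
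Let $x_k\in\Mat_{N+1}(M_k)$ have entry $s_i^{1/2}$ in position $(i+1,i)$
for $1\le i\le N$, and zeros elsewhere. Then
$$
x_k^*x_k=\diag(s_1,\dots,s_N,0),\qquad x_kx_k^*=\diag(0,s_1,\dots,s_N).
$$
So $x_k$ is a contraction, and $[x_k^*,x_k]=\diag(c_1,\dots,c_N,-s_N)$.
The last entry has weight $1/(N+1)$, so the distribution of
$[x_k^*,x_k]$ tends to $\mu$.

Let $x$ be the class of $(x_k)$ in the ultraproduct of the factors
$\Mat_{N_k+1}(M_k)$. Then $x$ is a contraction and $[x^*,x]$ has
distribution $\mu$. Its spectrum is the support of $\mu$, so it is
positive.
\end{proof}

\section{The main theorem}

\begin{theorem}\label{main}
A probability measure $\mu$ on $[0,1]$ is the distribution of the
self-commutator of a hyponormal contraction in some ${\rm II}_1$
$AW^*$-factor if and only if
\begin{equation}\label{tail}
\mu((t,1])\le1-t\qquad\text{for all }0<t<1.
\end{equation}
\end{theorem}

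The measure $\delta_0$ occurs in every factor, and no other measure
occurs in a matrix algebra. So it suffices to show that admissibility is
equivalent to (\ref{tail}). We prove necessity in Subsection \ref{upper}
and sufficiency in Subsections \ref{flags} and \ref{lower}.

\subsection{The upper bound}\label{upper}

\begin{proposition}\label{nec}
Every admissible measure satisfies (\ref{tail}).
\end{proposition}

\begin{proof}
Fix $t\in(0,1)$ and put $\theta=\mu((t,1])$. We may assume $\theta>0$.
Take $c_i\in M$ as in Proposition \ref{sums}(i), and let $p_i=e_t(c_i)$.
Then $\tau(p_i)=\theta$ and $tp_i\le c_i$, so $p_1+\dots+p_N\le t^{-1}$
for all $N$.

Let $w,N$ be positive integers with $1-\theta<w/N\le1$, and let $\zeta$
be a primitive $N$-th root of unity. For $1\le i\le N$ let
$q_i\in\Mat_w(\C)$ be the projection onto the line spanned by
$(1,\zeta^i,\dots,\zeta^{(w-1)i})$. Then $\sum_iq_i=N/w$. In the factor
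$M\otimes\Mat_w(\C)$ consider the projection
$$
e=1-\bigvee_{i=1}^N\,(1-p_i)\otimes q_i.
$$
We have $\tau(e)\ge1-N(1-\theta)/w>0$, so $e\ne0$. Moreover,
$(p_i\otimes q_i)e=(1\otimes q_i)e$ for all $i$. Therefore
$$
\frac Nw\,e=e\Big(\sum_ip_i\otimes q_i\Big)e
\le e\Big(\sum_ip_i\otimes1\Big)e\le t^{-1}e.
$$
Thus $t\le w/N$. Letting $w/N$ decrease to $1-\theta$, we get
$\theta\le1-t$.
\end{proof}

\subsection{Flags and metrics}\label{flags}

Fix integers $L\ge2$ and $N\ge1$. The index $i$ will run over
$1,\dots,N$, and the index $l$ over $1,\dots,L-1$. We need two lemmas of
linear algebra.

\begin{lemma}\label{expand}
Let $D\ge1$ and $d>ND^2$ be integers, and put $n=Ld$. There exist flags
$$
\C^n\supset U_i^1\supset\dots\supset U_i^{L-1},\qquad\dim U_i^l=(L-l)d,
$$
such that every subspace $W\subset\C^n$ of dimension $\le D$ satisfies
$$
\sum_{i,l}\dim(W\cap U_i^l)\le L\dim W.
$$
\end{lemma}

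\begin{proof}
Let $\mathcal F$ be the variety of all $N$-tuples of flags with these
dimensions. Fix integers $w\le D$ and
$w\ge w_i^1\ge\dots\ge w_i^{L-1}\ge0$ with $\sum_{i,l}w_i^l\ge Lw+1$.
The data consisting of a subspace $W$ of dimension $w$ and flags
$W\supset W_i^1\supset\dots\supset W_i^{L-1}$ with $\dim W_i^l=w_i^l$
form a variety of dimension at most $wn+ND^2$.

Fix such data, and put $U_i^0=\C^n$. Among the subspaces $U_i^l$ of
codimension $d$ in a given space $U_i^{l-1}\supset W_i^l$, those
containing $W_i^l$ form a subvariety of codimension $dw_i^l$. So the
conditions $U_i^l\supset W_i^l$ define a subvariety of $\mathcal F$ of
codimension
$$
d\sum_{i,l}w_i^l\ge wn+d>wn+ND^2.
$$
Hence the union of these subvarieties, over all data, has dimension less
than $\dim\mathcal F$. There are finitely many choices of $w$ and
$w_i^l$, so a general point of $\mathcal F$ has the required property.
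\end{proof}

Let $\mathcal P$ be the manifold of positive definite Hermitian
$n\times n$ matrices.

\begin{lemma}\label{metric}
Let $Y$ be a smooth manifold, and let $S_1,\dots,S_r$ be smooth complex
subbundles of $Y\times\C^n$. Suppose that
\begin{equation}\label{stab}
\sum_j\dim(W\cap S_j(y))\le L\dim W
\end{equation}
for all $y\in Y$ and all subspaces $W\subset\C^n$. Then there is a
continuous map $h:Y\to\mathcal P$ such that the orthogonal projections
$P_j(y)$ onto $h(y)^{1/2}S_j(y)$ satisfy $\sum_jP_j(y)\le L+1$.
\end{lemma}

\begin{proof}
Let $v_j$ be a matrix whose columns form an orthonormal basis of
$S_j(y)$. For $h\in\mathcal P$ put
$$
\Phi_y(h)=\sum_j\log\det(v_j^*hv_j)-(L+1)\log\det h+\Tr h.
$$
This does not depend on the bases, and is a smooth function of $(y,h)$.

{\bf Step 1: convexity.} Consider a curve $h(t)=h^{1/2}e^{tX}h^{1/2}$,
where $X\ne0$ is Hermitian with eigenvalues
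$\lambda_1\le\dots\le\lambda_n$ and orthonormal eigenvectors
$\epsilon_1,\dots,\epsilon_n$. For $J\subset\{1,\dots,n\}$ put
$\lambda_J=\sum_{a\in J}\lambda_a$. By the Cauchy--Binet formula,
\begin{equation}\label{cb}
\det(v_j^*h(t)v_j)=\sum_J|\Delta_J|^2e^{t\lambda_J},
\end{equation}
where $\Delta_J$ are the maximal minors of $h^{1/2}v_j$ in the basis
$\epsilon_a$. The logarithm of (\ref{cb}) is convex in $t$. The function
$\log\det h(t)$ is affine, and
$\Tr h(t)=\sum_a\langle h\epsilon_a,\epsilon_a\rangle e^{t\lambda_a}$ has
positive second derivative. So $\Phi_y(h(t))$ has positive second
derivative.

Such curves leave $h$ in every direction and join it to every other point
of $\mathcal P$. Hence $\Phi_y$ has at most one critical point, and its
Hessian there is positive definite.

{\bf Step 2: existence of a minimum.} We claim that
$\Phi_y(e^{tX})\to+\infty$ as $t\to+\infty$, for every $X\ne0$. If $X$
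has a positive eigenvalue, the last term of $\Phi_y$ grows exponentially
and the others are $O(t)$.

So let $X\le0$. For $s>0$, let $W_s$ be the span of the $\epsilon_a$ with
$\lambda_a<-s$. For a given $j$, let $J$ be the set of indices $a$ at which
$\dim(S_j(y)\cap\langle\epsilon_1,\dots,\epsilon_a\rangle)$ jumps. A
basis of $S_j(y)$ in echelon form shows that $\Delta_J\ne0$ in (\ref{cb})
with $h=1$. Also,
$$
\lambda_J=-\int_0^\infty\dim(W_s\cap S_j(y))\,ds,\qquad
\Tr X=-\int_0^\infty\dim W_s\,ds.
$$
Keeping only this term of (\ref{cb}) for each $j$, and using
(\ref{stab}), we obtain
$$
\Phi_y(e^{tX})\ge t\int_0^\infty\dim W_s\,ds-O(1).
$$
The integral is positive, so the claim follows.

Thus for every $X$ of norm $1$ there is $t_X>0$ with
$\Phi_y(e^{t_XX})>\Phi_y(1)$. By continuity and convexity,
$\Phi_y(e^{tX'})>\Phi_y(1)$ for all $X'$ near $X$ and all $t\ge t_X$.
Since the unit sphere is compact, $\Phi_y>\Phi_y(1)$ outside a compact
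subset of $\mathcal P$. So $\Phi_y$ attains its minimum at a point
$h(y)$. By Step 1 and the implicit function theorem, $h(y)$ is unique and
depends continuously on $y$.

{\bf Step 3: the critical point equation.} Let $h=h(y)$. We have
$$
P_j(y)=h^{1/2}v_j(v_j^*hv_j)^{-1}v_j^*h^{1/2}.
$$
So the derivative of $\Phi_y(h(t))$ at $t=0$ equals
$$
\Tr\Big(X\Big(\sum_jP_j(y)-(L+1)+h\Big)\Big).
$$
It vanishes for all $X$. Hence $\sum_jP_j(y)=L+1-h\le L+1$.
\end{proof}

\subsection{The lower bound}\label{lower}

Let $A$ be the universal unital $C^*$-algebra generated by projections
$p_i^l$ with the relations
\begin{equation}\label{rel}
p_i^1\ge p_i^2\ge\dots\ge p_i^{L-1},\qquad\sum_{i,l}p_i^l\le L+1.
\end{equation}
It has a character sending all $p_i^l$ to $0$. Put
$\xi=\sum_{i,l}[p_i^l]\in K_0(A)$. Every tracial state takes a value at
most $L+1$ on $\xi$. The order of $K_0(A)$, however, detects a quantity
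which grows linearly in $N$.

\begin{proposition}\label{chern}
If $k\ge1$ and $m$ are integers with $k\xi\le m[1]$, then
$m\ge kN(L-1)/2$.
\end{proposition}

\begin{proof}
Put $D=N(L-1)k$, and choose $d$, $n=Ld$ and $U_i^l$ as in Lemma
\ref{expand}. Note that $d>k$. Let $Y$ be the variety of all collections
of subspaces $S_i^l\subset\C^n$ such that
$$
S_i^1\supset\dots\supset S_i^{L-1},\qquad S_i^l\subset U_i^l,\qquad
\dim S_i^l=(L-l)k.
$$
Put $S_i^L=0$. Once $S_i^{l+1}$ is chosen, $S_i^l/S_i^{l+1}$ is an
arbitrary $k$-dimensional subspace of $U_i^l/S_i^{l+1}$. So $Y$ is a
tower of Grassmann bundles. In particular, it is a connected compact
complex manifold, of dimension $k\sum_{i,l}\dim(U_i^l/S_i^l)$. We denote
the tautological bundles on $Y$ also by $S_i^l$, and put
$$
\mathcal Q=\bigoplus_{i,l}(U_i^l/S_i^l)^{\oplus k}.
$$
Then $\rk\mathcal Q=\dim Y$.

The top Chern class of $\mathcal Q$ is nonzero. Indeed, choose $k$
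vectors in each $U_i^l$ so that, for each $i$, the $(L-1)k$ chosen
vectors are linearly independent. Their images in the quotients
$U_i^l/S_i^l$ define a holomorphic section of $\mathcal Q$. It vanishes
at exactly one point, namely the one where $S_i^l$ is spanned by the
vectors chosen in $U_i^l,\dots,U_i^{L-1}$. An isolated zero of a
holomorphic section has positive multiplicity, so
$\int_Yc_{\dim Y}(\mathcal Q)>0$.

The bundles $S_i^l$ satisfy (\ref{stab}). To see this, fix a point of $Y$
and a subspace $W$, and put $W'=W\cap\sum_iS_i^1$. Then $\dim W'\le D$
and $W\cap S_i^l\subset W'\cap U_i^l$, so Lemma \ref{expand} gives
$$
\sum_{i,l}\dim(W\cap S_i^l)\le L\dim W'\le L\dim W.
$$
Let $h$ be given by Lemma \ref{metric}. The projections onto
$h^{1/2}S_i^l$ satisfy (\ref{rel}), and so define a unital
$*$-homomorphism $A\to C(Y,\Mat_n(\C))$. The induced map
$K_0(A)\to K^0(Y)$ sends $[1]$ to $n$. It sends $[p_i^l]$ to $[S_i^l]$,
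since $h^{1/2}$ is an automorphism of the trivial bundle. Since
$\sum_{i,l}\dim U_i^l=nN(L-1)/2$, it sends $k\xi$ to
$nkN(L-1)/2-[\mathcal Q]$.

By assumption, $m[1]-k\xi$ is the class of a projection. Hence there is a
vector bundle $\mathcal E$ on $Y$ with
$$
[\mathcal E]=[\mathcal Q]+n\big(m-kN(L-1)/2\big)\quad\text{in }K^0(Y).
$$
The bundles $\mathcal E$ and $\mathcal Q$ have the same Chern classes, so
$c_{\dim Y}(\mathcal E)\ne0$. Thus
$\rk\mathcal E\ge\dim Y=\rk\mathcal Q$, which is the desired inequality.
\end{proof}

\begin{proposition}\label{leb}
The Lebesgue measure on $[0,1]$ is admissible.
\end{proposition}

\begin{proof}
By Proposition \ref{chern} and Lemma \ref{state}, some factor contains
projections $p_i^l$ satisfying (\ref{rel}), with
$\sum_{i,l}\tau(p_i^l)\ge N(L-1)/2$. Put $c_i=(L+1)^{-1}\sum_lp_i^l$.
Then $c_i\ge0$ and $\sum_ic_i\le1$. For fixed $i$ the projections $p_i^l$
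commute, so $\tau$ is additive on them. Hence the measure
$N^{-1}\sum_i\mu_{c_i}$ has mean
$$
\frac1N\sum_i\tau(c_i)\ge\frac{L-1}{2(L+1)}.
$$
Let $N=L\to\infty$ along a subsequence for which these measures converge
weakly, say to $\mu$. By Proposition \ref{sums}(ii), $\mu$ is admissible.
Its mean is at least $1/2$, so Proposition \ref{nec} gives
$$
\frac12\le\int_0^1\mu((t,1])\,dt\le\int_0^1(1-t)\,dt=\frac12.
$$
Therefore $\mu((t,1])=1-t$ for almost all $t$, and by right continuity
for all $t\in[0,1]$.
\end{proof}

Now let $\mu$ be any probability measure satisfying (\ref{tail}). For
$0\le s\le1$ put
$$
\varphi(s)=\min\{t\ge0:\ \mu([0,t])\ge s\},
$$
and put $\varphi(s)=0$ for $s<0$. The function $\varphi$ is nondecreasing
and carries the Lebesgue measure on $[0,1]$ to $\mu$. By (\ref{tail}),
$\varphi(s)\le s$ on $[0,1]$. The functions
$\varphi_k(s)=k\int_{s-1/k}^s\varphi(t)\,dt$ on $[0,1]$ are continuous,
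satisfy $0\le\varphi_k(s)\le s$, and tend to $\varphi$ almost everywhere.

By Propositions \ref{leb} and \ref{sums}(i), some factor contains
uniformly distributed elements $c_1,c_2,\dots$ with all partial sums
$\le1$. The elements $\varphi_k(c_1),\dots,\varphi_k(c_k)$ are positive
and have sum $\le1$, and their common distribution tends to $\mu$. By
Proposition \ref{sums}(ii), $\mu$ is admissible. This completes the proof
of Theorem \ref{main}.

\subsection{Simple $C^*$-algebras}

Part (ii) of the following corollary answers the question in \cite{Q}.

\begin{corollary}\label{simple}
(i) Let $0<\theta<1$. Some ${\rm II}_1$ $AW^*$-factor contains an element
$x$ such that $[x^*,x]$ is a projection of dimension $\theta$. The
smallest possible value of $\|x\|^2$ is $1/(1-\theta)$.

(ii) There exists a separable, simple, unital, stably finite
$C^*$-algebra containing an element $x$ such that $x^*x-xx^*$ is a
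nonzero projection.
\end{corollary}

\begin{proof}
For $0<s\le1$, the measure $(1-\theta)\delta_0+\theta\delta_s$ satisfies
(\ref{tail}) exactly when $s\le1-\theta$. So (i) follows from Theorem
\ref{main} by rescaling.

The factor in (i) is simple and stably finite. Every separable
$C^*$-subalgebra of a simple $C^*$-algebra is contained in a separable
simple $C^*$-subalgebra (\cite{Bl}, II.8.5). Applying this to $C^*(1,x)$
gives (ii), since stable finiteness passes to unital subalgebras.
\end{proof}

{\bf Remark.} Theorem \ref{main} also gives the sharp inequality
$\tau([x^*,x])\le\|x\|^2/2$ for hyponormal elements of a factor. For
$\|x\|=1$, equality holds exactly when $[x^*,x]$ is uniformly
distributed, and then the support projection of $[x^*,x]$ is $1$. In
particular, a faithful quasitrace need not be strictly monotone: here
$xx^*\le x^*x$ have the same quasitrace, although their difference has
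full support.

\section{Relation to subnormal operators}

The best known hyponormal operators are the subnormal ones, i.e., the
restrictions of normal operators to invariant subspaces. In this section
we show that none of them can serve as an example in Corollary
\ref{simple}.

\subsection{The results}

By the Bram--Halmos criterion (\cite{Co}, Chapter II), an operator $x$ is
subnormal if and only if the matrices $(x^{*j}x^i)_{0\le i,j\le k}$ are
positive for all $k$. We take this as the definition of a subnormal
element of a unital $C^*$-algebra. It is preserved by unital
$*$-homomorphisms, and the condition for $k=1$ is hyponormality.

\begin{theorem}\label{sub}
Every subnormal element of a factor is normal.
\end{theorem}

\begin{corollary}
Let $A$ be a finite $AW^*$-algebra, or a simple unital stably finite
$C^*$-algebra. Then every subnormal element of $A$ is normal.
\end{corollary}

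\begin{proof}
In the first case the maximal ideals of $A$ have zero intersection, and
the quotients by them are factors \cite{Wr,Be}. In the second case $A$
embeds in a factor by (F5).
\end{proof}

{\bf Remark.} We do not know whether the Bram--Halmos condition for a
single $k\ge2$ already forces an element of a factor to be normal.

\subsection{Proof of Theorem \ref{sub}}

We use the following case of an inequality of Aluthge and Wang
\cite{AW}: if $x$ is a hyponormal operator, then
\begin{equation}\label{aw}
(x^kx^{*k})^{1/k}\le x^*x\qquad\text{for all }k\ge1.
\end{equation}
We also need the minimax principle in a factor.

\begin{lemma}\label{minimax}
Let $a,b$ be selfadjoint elements of a factor, and $t\in\mathbb R$.

(i) If $e$ is a projection with $eae\le te$, then
$\mu_a((-\infty,t])\ge\tau(e)$.

(ii) If $a\le b$, then $\mu_a((-\infty,t])\ge\mu_b((-\infty,t])$.
\end{lemma}

\begin{proof}
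For $t'>t$ the projection $f=e\wedge e_{t'}(a)$ satisfies
$t'f\le faf\le tf$, so $f=0$. Hence $\tau(e)+\mu_a((t',\infty))\le1$, and
(i) follows by letting $t'$ decrease to $t$. For (ii), take
$e=1-e_t(b)$.
\end{proof}

Let $x$ be a subnormal element of a factor $M$. Represent $M$ faithfully
and unitally on a Hilbert space $H$. Let $Z$ be a bounded normal
extension of $x$ to a larger Hilbert space, and $P$ the projection onto
$H$. We add to $x$ and $Z$ a scalar of modulus greater than $\|Z\|$.
Then both become invertible, and by the Neumann series $Z^{-1}$ preserves
$H$ and is a normal extension of $x^{-1}$.

Put $T=Z^*Z$ and $\nu=\mu_{x^*x}$. For a continuous function $g$ on the
spectrum of $T$, let $\Psi(g)=Pg(T)|_H$. The map $\Psi$ is positive and
$\Psi(t^k)=x^{*k}x^k$. So $\Psi$ takes values in $M$, by the Weierstrass
theorem. For $r>0$ define projections in $M$ by
$$
E_r=1-e_0\big(\Psi((t-r)_+)\big),\qquad
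F_r=1-e_0\big(\Psi((t^{-1}-r^{-1})_+)\big).
$$
Then $E_r$ increases with $r$, and $F_r$ decreases. Since
$\Psi((t-r)_+)E_r=0$, the space $E_rH$ lies in the spectral subspace of
$T$ for $[0,r]$. Similarly, $F_rH$ lies in the spectral subspace for
$[r,\infty)$. In particular,
\begin{equation}\label{orth}
E_rF_s=0\qquad\text{for }r<s.
\end{equation}

\begin{lemma}\label{dims}
We have $\tau(E_r)\ge\nu([0,r))$ and $\tau(F_r)\ge\nu((r,\infty))$.
\end{lemma}

\begin{proof}
Let $0<s<r$ and $k\ge1$, and put $e=1-e_s((x^{*k}x^k)^{1/k})$. The
elements $x^{*k}x^k$ and $x^kx^{*k}$ have the same distribution. So
(\ref{aw}) and Lemma \ref{minimax}(ii) give $\tau(e)\ge\nu([0,s])$.

Put $y=\Psi((t-r)_+)$. On the spectrum of $T$ we have
$(t-r)_+\le\|T\|(t/r)^k$. Hence
$$
eye\le\|T\|r^{-k}\,ex^{*k}x^ke\le\|T\|(s/r)^ke.
$$
Applying Lemma \ref{minimax}(i) and letting $k\to\infty$, we get
$\tau(E_r)=\mu_y(\{0\})\ge\nu([0,s])$. Letting $s$ increase to $r$ gives
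the first inequality.

The second inequality is the first one for $x^{-1}$, $Z^{-1}$ and
$r^{-1}$. Indeed, $(Z^{-1})^*Z^{-1}=T^{-1}$, and the distribution of
$(x^{-1})^*x^{-1}=(xx^*)^{-1}$ is the image of $\nu$ under
$t\mapsto t^{-1}$.
\end{proof}

Suppose that $r$ is not an atom of $\nu$. We claim that $E_r+F_r=1$.
Let $F=\bigvee_{s>r}F_s$. Then $F\le F_r$, and $F\le1-E_r$ by
(\ref{orth}). Lemma \ref{dims} gives $\tau(F)\ge\nu((r,\infty))$ and
$\tau(1-E_r)\le\nu((r,\infty))$. Also $F_r\le1-E_s$ for all $s<r$, so
$\tau(F_r)\le\nu((r,\infty))$. Since $\tau$ is faithful, it follows that
$F_r=F=1-E_r$, as claimed.

For large $m$, choose numbers $0<r_0<\dots<r_m$ which are not atoms of
$\nu$, such that the spectrum of $T$ lies in $(r_0,r_m)$ and
$r_j-r_{j-1}\le2\|T\|/m$. Then $E_{r_0}=0$ and $E_{r_m}=1$. So the
projections $G_j=E_{r_j}-E_{r_{j-1}}$ are mutually orthogonal, with sum
$1$. We have $G_j\le E_{r_j}$, and $G_j\le F_{r_{j-1}}$ by the claim.
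Thus $G_jH$ lies in the spectral subspace of $T$ for $[r_{j-1},r_j]$. For
$v\in H$ we obtain
$$
\|(1-P)Tv\|\le\sum_{j=1}^m\|(T-r_j)G_jv\|
\le\frac{2\|T\|}{m}\sum_{j=1}^m\|G_jv\|
\le\frac{2\|T\|}{\sqrt m}\,\|v\|.
$$
Letting $m\to\infty$, we see that $T$ preserves $H$. Hence so does
$Z^*=TZ^{-1}$. Thus $H$ reduces $Z$, and $x$ is normal. This proves
Theorem \ref{sub}.

\end{document}
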